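\documentclass[11pt, oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{conjecture}[Theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\RE}{Re}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\epsilon}
\newcommand{\gb}{\bar{g}}

\begin{document}

\title{Static equilibrium of two convex bodies in general relativity}
\author{Claude}
\date{Autonomous unpublished manuscript}

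\begin{abstract}
We construct smooth, asymptotically flat, static solutions of the Einstein equations whose matter consists of two disjoint convex bodies. The gravitational field can be arbitrarily weak and the stress arbitrarily small compared with the energy density, so all the classical energy conditions hold. This disproves the static $n$-body conjecture when separation means that the bodies have disjoint convex hulls. We also disprove it for bodies separated by a complete embedded minimal plane.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $g$ be a Riemannian metric and $u$ a positive function on $\R^3$. In units where $8\pi G=1$, the static spacetime $-u^2dt^2+g$ solves the Einstein equations with energy density $\rho$ and stress tensor $\tau$ if
\begin{equation}\label{eq:static}
u\Ric_g-\nabla^2_gu=\tfrac u2\big((\rho-\tr_g\tau)g+2\tau\big),\qquad \Delta_gu=\tfrac u2(\rho+\tr_g\tau).
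\end{equation}
In particular $R_g=2\rho$. The components of the support of $(\rho,\tau)$ are called the \emph{bodies}. Outside them, $(g,u)$ is a static vacuum pair.

In Newtonian gravity, two bodies with disjoint convex hulls cannot be at rest, because the force across a separating plane does not vanish. Equilibria with intersecting hulls do exist. They were constructed for elastic bodies by R.~Beig and B.~Schmidt \cite{BeS}, and in general relativity by L.~Andersson and Schmidt \cite{AS}. The following expectation was recorded by Beig and R.~Schoen \cite{BS}; see also \cite{Beig}.

\begin{conjecture}[Static $n$-body conjecture]\label{conj}
Under a suitable energy condition, there is no asymptotically flat static solution with $n>1$ bodies that are suitably separated.
\end{conjecture}

The conjecture also enters Bartnik's static extension problem. Z.~An and L.-H.~Huang \cite{AH} solve that problem near Euclidean data on large classes of connected boundaries, including all convex ones. They point to Conjecture~\ref{conj} as the likely obstacle when the boundary has several components.

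The separation condition is not specified in \cite{BS}, and finding it is part of the problem \cite{AS}. For two compact sets in Euclidean space the following conditions are equivalent, and each makes sense in $(\R^3,g)$:
\begin{enumerate}
\item[(a)] a complete totally geodesic plane separates the sets;
\item[(b)] the sets have disjoint convex hulls;
\item[(c)] a complete, properly embedded minimal plane separates the sets.
\end{enumerate}
Beig and Schoen proved Conjecture~\ref{conj} under (a), assuming only $\rho\ge0$. Other partial results are due to H.~M\"uller zum Hagen \cite{MzH} in axial symmetry, and to C.~Cederbaum and G.~Galloway \cite{CG} for bodies enclosed by photon spheres. Condition (a) is very restrictive, since a generic metric has no totally geodesic surface. Conditions (b) and (c) do not have this defect.

In this paper we show that Conjecture~\ref{conj} is false under (b) and under (c). We write $\gb$ for the Euclidean metric and fix $q\in(\frac12,1)$.

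\begin{Definition}\label{def:main}
A \emph{static two-body solution} is a smooth solution of \eqref{eq:static} on $\R^3$, with $(g-\gb,u-1)\in C^{2,\alpha}_{-q}$, that has exactly two bodies $B_1,B_2$, each a smoothly embedded closed ball with $\rho>0$ in its interior. A body is \emph{convex} if its boundary has positive definite second fundamental form and it contains every minimizing geodesic of $(\R^3,g)$ that joins two of its points.
\end{Definition}

We measure $\tau$ in the operator norm of $g$. The inequality $|\tau|\le\kappa\rho$ with $\kappa=1$ is the dominant energy condition. With $\kappa\le\frac13$ it implies the null, weak, dominant and strong energy conditions. In the next three theorems, the solutions can be chosen arbitrarily close to $(\gb,1)$ in $C^1_{-q}$.

\begin{Theorem}\label{thm:convex}
For every $\kappa\in(0,1]$ there is a static two-body solution with $|\tau|\le\kappa\rho$ in which both bodies are convex.
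\end{Theorem}

The mechanism is gravitational lensing. The first body is a ball of mass of order $\ep$ at the origin. The second is a light needle of length of order $\ep^{-1}$ that passes above it. Geodesics are deflected by an angle of order $\ep$, so the needle can be convex even though its two tips lie below the center of mass of the ball. The ball then pulls the tips up and the middle of the needle down, and the forces can balance. We give the ball a quadrupole and an octupole moment, so that the shortest path between the tips is stable and passes above the ball.

\begin{Theorem}\label{thm:minimal}
For every $\kappa\in(0,1]$ there is an axially symmetric static two-body solution with $|\tau|\le\kappa\rho$ whose bodies are separated by a complete, properly embedded minimal plane.
\end{Theorem}

In both theorems the gap between the bodies is small compared with the larger body. If only the dominant energy condition is imposed, a gap of fixed relative size does not restore the conjecture.

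\begin{Theorem}\label{thm:dec}
There are two fixed disjoint Euclidean balls that are the bodies of static two-body solutions with $|\tau|\le\rho$. In these solutions both bodies are convex, and they are separated by a complete, properly embedded minimal plane.
\end{Theorem}

Deleting the interiors of the bodies in Theorem~\ref{thm:convex} shows that convexity of the components is no obstruction to static vacuum extensions of a disconnected boundary.

\begin{Corollary}
There is an asymptotically flat static vacuum manifold bounded by two strictly convex spheres, on each of which the Bartnik boundary data are those of a compact ball of nonnegative scalar curvature.
\end{Corollary}

We remark on the scope of these results. The second body is always much lighter than the first. We impose energy conditions but no constitutive law on the matter. We do not decide whether (b) and (c) can hold together under the strong energy condition. Nor do we exclude a version of Conjecture~\ref{conj} that assumes both the strong energy condition and a quantitative gap.

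The reduced equations and the removal of the self-force in Section~\ref{sec:reduced} follow Andersson, Beig and Schmidt \cite{ABS,AS}. Those works deform a Newtonian equilibrium of fixed shape, which could not produce Theorems~\ref{thm:convex}--\ref{thm:dec}. We use instead an existence criterion, Theorem~\ref{thm:criterion}, based on the duality between admissible stresses and virtual displacements that is familiar from limit analysis in mechanics. The function $\Phi$ in Section~\ref{sec:convex} is the Fermat potential of lensing theory \cite{SEF}. Theorem~\ref{thm:dec} uses the known repulsion of a membrane under tension \cite{IS}. For related effects of internal stress on test bodies, see \cite{Harte,Tak}.

Section~\ref{sec:prelim} fixes notation and solves the divergence equation for the stress. Section~\ref{sec:reduced} constructs the first body, and Section~\ref{sec:criterion} gives the criterion for adding a second. Theorem~\ref{thm:convex} is proved in Section~\ref{sec:convex}, and Theorems~\ref{thm:minimal} and~\ref{thm:dec} in Section~\ref{sec:minimal}.

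\section{Preliminaries}\label{sec:prelim}

\subsection{Basic definitions and notations}

Fix $p>3$, and write $\langle x\rangle=1+|x|$. Let $W^{j,p}_{-q}$ be the weighted Sobolev spaces on $\R^3$ of \cite{Bartnik}. We recall from there that $W^{2,p}_{-q}\subset C^1_{-q}$, that $\Delta:W^{2,p}_{-q}\to L^p_{-q-2}$ is an isomorphism, and that $\Delta:W^{2,p}_{-q-1}\to L^p_{-q-3}$ is injective with closed range.

Let $\mathsf G$ be either the group generated by the reflections in $x_1$ and in $x_2$, or the group $O(2)$ acting on $(x_1,x_2)$. Unless stated otherwise, fields and domains are $\mathsf G$-invariant.

Set $U=\log u$, $k=u^2g$ and $|k|=\det(k_{ij})$. From now on $\Gamma$, $\nabla$, traces and index operations refer to $k$, except where a subscript says otherwise. We describe the matter by the densities
\[
\mu=\tfrac12|k|^{1/2}u^{-2}(\rho+\tr_g\tau),\qquad \sigma^{ij}=|k|^{1/2}\tau^{ij}.
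\]
By the conformal transformation formulas, \eqref{eq:static} is equivalent to
\begin{equation}\label{eq:conf}
\Ric_k-2\,dU\otimes dU=|k|^{-1/2}\big(\sigma-(\tr\sigma)k\big),\qquad \Delta_kU=|k|^{-1/2}\mu.
\end{equation}
The Bianchi identity requires the vanishing of
\[
\Lambda(\mu,\sigma)^i=\partial_j\sigma^{ij}+\Gamma^i_{jl}\sigma^{jl}+2\mu\nabla^iU.
\]
The condition $|\tau|\le\kappa\rho$ says that $(\mu,\sigma)$ takes values in the closed convex cone
\[
\mathcal K=\big\{(\mu,\sigma):|\sigma|_k\le\kappa(2\mu-\tr\sigma)\big\}.
\]
This cone contains all pairs with $|\sigma|_k\le\frac\kappa2\mu$.

A fixed Euclidean ball, with center $o$, is convex for every metric that is uniformly $C^1$-close to $\gb$. Indeed, minimizing geodesics between its points stay in a fixed larger ball, on which $|x-o|^2$ is strictly convex.

\subsection{The divergence equation}

A compact domain $B$ is \emph{admissible} if $B=\{d\ge0\}$ for a smooth function $d$, and there is a point $o\in\Int B$ on the $x_3$-axis with $(x-o)\cdot\partial d<0$ on $\{d=0\}$. Let $\chi=e^{-1/d}$ in $\Int B$ and $\chi=0$ elsewhere. We use two Banach spaces of continuous fields that vanish outside $\Int B$:
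\begin{itemize}
\item $\mathcal Y$ consists of the tensor fields with $\sup|\sigma|/\chi<\infty$.
\item $\mathcal F$ consists of the vector fields with $\sqrt d\,|f|/\chi\to0$ at $\partial B$, with norm $\sup\sqrt d\,|f|/\chi$.
\end{itemize}
Vector fields in $\mathcal Y$ belong to $\mathcal F$, and $C^\infty_c(\Int B)$ is dense in $\mathcal F$.

The next operator is of Bogovskii type; compare \cite{CM,IMOT}. We include the proof because we need the weighted bound.

\begin{lemma}\label{lem:bog}
There are $b\in C_c^\infty(\Int B)$ with $\int b=e_3$ and a compact linear map $S$ from $\mathcal F$ to the symmetric tensors in $\mathcal Y$ such that
\[
\partial_j(Sf)^{ij}=f^i-\Big(\int f^3\Big)b^i\qquad\text{in }\R^3.
\]
If $f\in\mathcal F\cap W^{j,p}(\R^3)$ with $j\ge0$, then $Sf\in W^{j+1,p}(\R^3)$.
\end{lemma}

\begin{proof}
Let $\omega\in C_c^\infty(\Int B)$ be radial about $o$, with $\int\omega=1$. Take its support so small that $(x-z)\cdot\partial d(x)<0$ for all $x\in\partial B$ and $z\in\supp\omega$. Define
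\[
\sigma_{y,z}=(y-z)\otimes(y-z)\int_0^1\delta_{z+t(y-z)}\,dt,\qquad
Sf=\omega M-\iint\big(f(y)\cdot\partial\omega(z)\big)\sigma_{y,z}\,dy\,dz,
\]
where $M^{ij}=\int y^if^j\,dy$. By invariance, $M$ is diagonal and $\int f$ is parallel to $e_3$. The divergence of $\sigma_{y,z}$ is $(y-z)(\delta_z-\delta_y)$, and $\int(y-z)^i\partial_j\omega(z)\,dz=\delta_{ij}$. This gives the stated identity with $b=-x\,\partial_3\omega$.

A change of variables gives
\[
(Sf-\omega M)(x)=-\int(x-y)\otimes(x-y)\int_1^\infty f(y)\cdot\partial\omega\big(y+r(x-y)\big)r^3\,dr\,dy.
\]
Substituting $r=1+s/|x-y|$ shows that the kernel is a sum of terms that are smooth in $x$ and in $x-y\ne0$, and homogeneous in $x-y$ of degrees $1,0,-1,-2$. So $S$ is a pseudodifferential operator of order $-1$, and it gains one derivative in $L^p$.

The kernel vanishes unless $x$ lies on a segment from $y$ to $\supp\omega$. Thus $Sf$ vanishes outside $B$. If $d(x)$ is small, then $d(y)\le d(x)-c|x-y|$ for all such $y\in B$. Since $e^{-1/d}d^{-1/2}$ increases with $d$ for small $d$, we obtain
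\[
|Sf(x)|\le C\|f\|_{\mathcal F}\frac{\chi(x)}{\sqrt{d(x)}}\int_{|x-y|\le Cd(x)}\frac{dy}{|x-y|^2}\le C\|f\|_{\mathcal F}\sqrt{d(x)}\,\chi(x).
\]
Together with the $W^{1,p}$ bound, this proves compactness.
\end{proof}

\section{The reduced system and the first body}\label{sec:reduced}

Let $B_1=\{|x|\le a\}$ with $a=\frac1{10}$ and $d=a^2-|x|^2$. Let $\chi_1,\mathcal F_1,S_1,b_1$ be the associated objects, with $o=0$. Fix a smooth function $\mu_1$ with $c\chi_1\le\mu_1\le C\chi_1$ and $\int\mu_1=4\pi$. Let $V$ be the decaying solution of $\Delta V=\mu_1$.

Put $W^l=k^{ij}\Gamma^l_{ij}$. The \emph{reduced system} is \eqref{eq:conf} with $\Ric_k$ replaced by $\Ric_k-\frac12L_Wk$. We solve it with the sources
\[
\mu=\ep\mu_1+\mu',\qquad\sigma=S_1f_1+\sigma',
\]
together with the following equation for $f_1\in\mathcal F_1$:
\begin{equation}\label{eq:f1}
f_1^i+\Gamma^i_{jl}(S_1f_1)^{jl}+2\ep\mu_1\nabla^iU=0.
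\end{equation}
Equation \eqref{eq:f1} says that $\Lambda(\ep\mu_1,S_1f_1)$ is the multiple $-(\int f_1^3)\,b_1$ of $b_1$.

\begin{lemma}\label{lem:reduced}
For $(\ep,\mu',\sigma')$ near zero in $\R\times L^p_{-q-2}$, the reduced system and \eqref{eq:f1} have a unique small solution $(k-\gb,U,f_1)\in W^{2,p}_{-q}\times\mathcal F_1$. It depends smoothly on $(\ep,\mu',\sigma')$. The solution $(k_\ep,U_\ep,f_{1,\ep})$ with $(\mu',\sigma')=0$ satisfies, in these norms,
\[
k_\ep-\gb=O(\ep^2),\qquad U_\ep-\ep V=O(\ep^3),\qquad f_{1,\ep}=O(\ep^2).
\]
\end{lemma}

\begin{proof}
The linearization at zero in $(k,U,f_1)$ is triangular, with diagonal entries $-\frac12\Delta$, $\Delta$ and the identity. So the Implicit Function Theorem applies. When $(\mu',\sigma')=0$, the equations are invariant under $(\ep,U)\mapsto(-\ep,-U)$. Hence $k_\ep$ and $f_{1,\ep}$ are even in $\ep$, and $U_\ep$ is odd.
\end{proof}

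In particular $(k_\ep,U_\ep)$, and every pair within distance $\ep^3$ of it in $W^{2,p}_{-q}$, satisfies
\begin{equation}\label{eq:est}
\begin{split}
|k-\gb|+\langle x\rangle|\partial k|&\le C\ep^2\langle x\rangle^{-q},\\
|U-\ep V|+\langle x\rangle|\partial(U-\ep V)|&\le C\ep^3\langle x\rangle^{-q},
\end{split}
\end{equation}
where $C$ is independent of $\ep$.

\begin{lemma}\label{lem:gauge}
After shrinking the neighborhood in Lemma~\ref{lem:reduced}, the following holds for every admissible $B_2$ disjoint from $B_1$. Suppose that $(\mu',\sigma')$ is the sum of a smooth pair supported in $B_2$ and a pair $(0,S_2f_2)$ with $f_2\in\mathcal F_2$. Suppose also that $\Lambda(\mu',\sigma')=0$. Then $(k,U)$ is smooth, solves \eqref{eq:conf}, and satisfies $(k-\gb,U)\in C^{2,\alpha}_{-q}$.
\end{lemma}

\begin{proof}
If $\sigma\in W^{j,p}$, then $k,U\in W^{j+2,p}_{\rm loc}$ by elliptic regularity. The equations \eqref{eq:f1} and $\Lambda(\mu',\sigma')=0$ then give $f_1,f_2\in W^{j,p}$, so $\sigma\in W^{j+1,p}$ by Lemma~\ref{lem:bog}. Thus all fields are smooth. Schauder estimates in the vacuum region give the decay of all derivatives, and hence $W\in W^{2,p}_{-q-1}$.

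The Bianchi identity applied to the reduced system gives
\begin{equation}\label{eq:W}
\Delta_kW+\Ric_k(W)=-2|k|^{-1/2}\Lambda(\mu,\sigma)=c\,|k|^{-1/2}b_1
\end{equation}
for a constant $c$. Since $\int\Delta W=0$ on $W^{2,p}_{-q-1}$ and $\int b_1\ne0$, we have
\[
\|W\|_{W^{2,p}_{-q-1}}+|c|\le C\|\Delta W-c\,b_1\|_{L^p_{-q-3}}.
\]
By \eqref{eq:W}, the right side is at most $C\|k-\gb\|_{W^{2,p}_{-q}}\big(\|W\|_{W^{2,p}_{-q-1}}+|c|\big)$. The constants do not depend on $B_2$. So $W=0$ if $k-\gb$ is small.
\end{proof}

In particular, $(k_\ep,U_\ep)$ is a smooth static solution with the single body $B_1$.

\section{Sufficient condition for existence}\label{sec:criterion}

Fix $\kappa$, a small $\ep>0$, and an admissible domain $B=B_2$ disjoint from $B_1$. Until the last step of the proof of Theorem~\ref{thm:criterion}, the operator $\Lambda$ and the cone $\mathcal K$ refer to $(k,U)=(k_\ep,U_\ep)$.

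\begin{definition}
An \emph{obstruction} on $B$ is an invariant one-form $X$ on $\Int B$, whose coefficients are Radon measures, such that
\begin{equation}\label{eq:obs}
\langle X,\Lambda(\mu,\sigma)\rangle\ge0
\end{equation}
for all $\mathcal K$-valued pairs $(\mu,\sigma)\in C^\infty_c(\Int B)$.
\end{definition}

By averaging over $\mathsf G$, it makes no difference whether the test pairs are required to be invariant. As an example, in the Newtonian limit $dx_3$ is an obstruction whenever $B$ lies above $B_1$.

\begin{lemma}\label{lem:obs}
Let $X$ be an obstruction. Then $X\in W^{1,p}_{\rm loc}$, and the following hold.
\begin{enumerate}
\item We have $X(\nabla U)\ge0$. The Euclidean symmetric gradient $e(X)$ satisfies
\[
|e(X)|\le C_\kappa\big(|\partial U|+|\partial k|\big)|X|,
\]
where $C_\kappa$ depends only on $\kappa$.
\item For every segment $[y,y']\subset\Int B$,
\[
\big|(X(y)-X(y'))\cdot(y-y')\big|\le C_\kappa|y-y'|\int_{[y,y']}\big(|\partial U|+|\partial k|\big)|X|\,ds.
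\]
\item If $X$ vanishes on a nondegenerate solid triangle, then $X\equiv0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Test \eqref{eq:obs} with $(\mu,\mu T)$, where $\mu\ge0$ and $T$ is any smooth symmetric tensor with $|T|_k\le\kappa/2$. This shows that $X(\nabla U)$ is a nonnegative measure, and that the symmetrized covariant derivative of $X$ is a measure dominated by $C\kappa^{-1}X(\nabla U)$. The bound in (1) follows in the sense of measures.

We have $\Delta X_i=2\partial_je(X)_{ij}-\partial_i\tr_{\gb}e(X)$. Hence $X\in L^r_{\rm loc}$ for $r<\frac32$. Moreover, for $1<r<\infty$, $X\in L^r_{\rm loc}$ implies $e(X)\in L^r_{\rm loc}$ and so $X\in W^{1,r}_{\rm loc}$. Iterating gives $X\in W^{1,p}_{\rm loc}$. Item (2) follows by mollifying $X$ and integrating along the segment.

For (3), consider a regular tetrahedron of side $\ell$ in a compact subset of $\Int B$, and suppose that $X$ vanishes at three of its vertices. Let $M$ be the maximum of $|X|$ on it. Applying (2) to the three edges at the fourth vertex gives $|X|\le C\ell M$ there. Applying (2) to the segments from any point to the four vertices then gives $M\le C\ell M$. So $X$ vanishes on the tetrahedron if $\ell$ is small. It follows that $X$ vanishes on an open set, and that any ball $B'\Subset\Int B$ on which $X$ vanishes can be enlarged. Since $\Int B$ is connected, $X\equiv0$.
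\end{proof}

\begin{theorem}\label{thm:criterion}
Given $\kappa$ and $\mu_1$, there is $\ep_0>0$ with the following property. Let $0<\ep<\ep_0$, and let $B_2$ be an admissible domain, disjoint from $B_1$, that carries no nonzero obstruction. Then there are invariant static two-body solutions with bodies $B_1,B_2$ and $|\tau|\le\kappa\rho$, for which $(k,U)$ is arbitrarily close to $(k_\ep,U_\ep)$ in $W^{2,p}_{-q}$.
\end{theorem}

\begin{proof}
Let $\mathcal E$ be the space of pairs $(c\chi+\mu_0,\sigma_0+Sf)$, with $c\in\R$, $\mu_0,\sigma_0\in C^\infty_c(\Int B)$ and $f\in\mathcal F$. Then $\Lambda$ maps $\mathcal E$ into $\mathcal F$. By Lemma~\ref{lem:bog}, the map $f\mapsto\Lambda(0,Sf)$ is a compact perturbation of the identity. So $\Lambda(\mathcal E)$ is closed and has finite codimension. Moreover, there is a finite-dimensional space $\mathcal E_0\subset\mathcal E$ of smooth pairs such that
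\begin{equation}\label{eq:onto}
\mathcal E_0\times\mathcal F\ni(e,f)\longmapsto\Lambda\big(e+(0,Sf)\big)
\end{equation}
is a Fredholm map onto $\Lambda(\mathcal E)$.

Let $\mathcal P$ be the convex cone of pairs $(\mu,\sigma)\in\mathcal E$ such that $(\mu-c\chi,\sigma)$ is $\mathcal K$-valued for some $c>0$. It contains $(\chi,0)$, and it is stable under perturbations that are small in $\mathcal Y$. By the Open Mapping Theorem, $\Lambda(\mathcal P)$ is an open convex cone in $\Lambda(\mathcal E)$.

We claim that $\Lambda(\mathcal P)=\mathcal F$. If not, the Hahn--Banach Theorem gives a nonzero $X\in\mathcal F^*$ that is nonnegative on $\Lambda(\mathcal P)$. Since $C_c^\infty(\Int B)$ is dense in $\mathcal F$, we may regard $X$ as a nonzero invariant measure. If $(\mu,\sigma)$ is an invariant test pair in \eqref{eq:obs}, then $(\mu+c\chi,\sigma)\in\mathcal P$ for all $c>0$. Letting $c\to0$ shows that $X$ is an obstruction, contrary to the hypothesis.

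Thus \eqref{eq:onto} is onto $\mathcal F$, and there is $(\mu_*,\sigma_*)\in\mathcal P$ with $\Lambda(\mu_*,\sigma_*)=0$. For small $t\in\R$ and $w=(e,f)$, put
\[
(\mu_w,\sigma_w)=(\mu_*,\sigma_*)+e+(0,Sf).
\]
Let $(k,U)$ be given by Lemma~\ref{lem:reduced} with $(\mu',\sigma')=t(\mu_w,\sigma_w)$, and compute $\Lambda(\mu_w,\sigma_w)\in\mathcal F$ using this $(k,U)$. The result is a smooth function of $(t,w)$ that reduces to \eqref{eq:onto} at $t=0$. By the Implicit Function Theorem it vanishes at some $w=w(t)$, with $w(t)\to0$ as $t\to0$. Lemma~\ref{lem:gauge} then gives a smooth solution of \eqref{eq:conf}.

For small $t>0$, the pair $(\mu_w-c\chi,\sigma_w)$ is $\mathcal K$-valued for the new metric $k$ and some $c>0$. On $B_1$ we have $\mu\ge c\ep\chi_1$ and $|\sigma|\le C\ep^2\chi_1$. So $|\tau|\le\kappa\rho$, and $\rho>0$ inside both bodies, provided that $\ep_0$ is small.
\end{proof}

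The next lemma is our main tool for excluding obstructions. It expresses the fact that a triangular truss can carry a load from its tip to its base. For $0<h\le D\le R$, let $T$ be the solid triangle with vertices
\begin{equation}\label{eq:triangle}
P=(R,0,-h),\qquad Q_1=(0,0,D),\qquad Q_2=(0,0,2D).
\end{equation}

\begin{lemma}\label{lem:truss}
There is an absolute constant $c_0>0$ with the following property. Let $X$ be an invariant one-form, continuous near $T$, and let $M=\max_T|X|$. Suppose that, for some $\vartheta<c_0h$,
\begin{gather*}
\big|(X(y)-X(y'))\cdot(y-y')\big|\le\vartheta M\quad\text{for all }y,y'\in T,\\
X_3(Q_1)\ge0,\qquad X(P)\cdot P\ge-\vartheta M.
\end{gather*}
Then $M=0$.
\end{lemma}

\begin{proof}
By invariance, $X_2=0$ on $T$, and $X_1=0$ at $Q_1$ and $Q_2$. Put $c=X_3(Q_1)\ge0$ and $X'=X-c\,dx_3$. Then $X'(Q_1)=0$ and $D|X'(Q_2)|\le\vartheta M$. So for $y\in T$,
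\[
|X'(y)\cdot(y-Q_1)|\le\vartheta M,\qquad|X'(y)\cdot(y-Q_2)|\le4\vartheta M.
\]
Subtracting gives $D|X_3'(y)|\le5\vartheta M$, and then $y_1|X_1(y)|\le11\vartheta M$. This bounds $R|X_1(y)|$ by $C\vartheta M$ when $y_1\ge R/2$. When $y_1\le R/2$, the same bound follows from the segment $[y,P]$. Hence $M\le c+C\vartheta M/D$. Finally,
\[
-\vartheta M\le X(P)\cdot P=RX_1(P)-hX_3'(P)-hc\le16\vartheta M-hc.
\]
So $M\le C\vartheta M/h$.
\end{proof}

\section{Convex bodies}\label{sec:convex}

In this section $\mathsf G$ is the reflection group. We write $x=(x_1,\theta)$ with $\theta=(x_2,x_3)$, and we use $\partial$ for Euclidean gradients. The constants are chosen in the order $A,h,D,\eta,\ep$.

\subsection{The lens}

Define
\[
\psi(\theta)=\frac1{2\pi}\int_{\R^3}\log|\theta-\theta'|\,\mu_1(x')\,dx',\qquad\text{so that}\qquad\partial\psi(\theta)=\int_{-\infty}^\infty\partial_\theta V(x_1,\theta)\,dx_1.
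\]
Let $\zeta=x_3+ix_2=re^{i\varphi}$. We take $\mu_1$ to be a constant multiple of $\chi_1(1-\alpha_2\RE\zeta^2-\alpha_3\RE\zeta^3)$. Its center of mass is the origin, so $V=-|x|^{-1}+O(|x|^{-3})$, with the corresponding bounds on derivatives. Expanding the logarithm shows that, for any small $A>0$, we can choose small $\alpha_2,\alpha_3>0$ with
\[
\psi=2\log r+A\big(r^{-2}\cos2\varphi+r^{-3}\cos3\varphi\big)\qquad\text{for }r\ge a.
\]
Put $\Phi_0=|\theta|^2-\psi$ and $\phi(r)=\Phi_0(0,r)$. Fix $A$ so small that $\phi''>0$ on $[a,\infty)$ and the minimum point $z_*$ of $\phi$ exceeds $\frac12$. Note that $\phi(z_*)<1$, whereas $\Phi_0\ge-2\log(2a)>3$ for $r\le a$.

Let $\mathcal G$ be the set of points $\theta$ at which $\partial^2\Phi_0>0$ and the graph of $\Phi_0$ lies strictly above its tangent plane away from $\theta$. This set is open, because $\Phi_0$ grows quadratically.

\begin{lemma}\label{lem:ray}
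The set $\mathcal G$ contains $(0,z)$ for all $z\ge z_*$.
\end{lemma}

\begin{proof}
Let $\lambda=\phi'(z)\ge0$. The Hessian at $(0,z)$ is diagonal, with positive entries $\lambda/z+A(4z^{-4}+9z^{-5})$ and $\phi''(z)$. For $r\ge a$ we have
\[
\Phi_0-\lambda x_3\ge\phi(r)-\lambda r\ge\phi(z)-\lambda z,
\]
with equality throughout only if $\varphi=0$ and $r=z$. For $r<a$ we have
\[
\Phi_0-\lambda x_3>3-\lambda a>\phi(z_*)-\lambda z_*\ge\phi(z)-\lambda z.\qedhere
\]
\end{proof}

Fix $z_0\in(\frac12,z_*)$ such that $(0,z)\in\mathcal G$ for all $z\ge z_0$. Set
\[
h=-\tfrac14\phi'(z_0)>0,\qquad\theta_0=(0,z_0),\qquad\beta=(0,-2h),\qquad\Phi=|\theta-\beta|^2-\psi.
\]
Then $\Phi-\Phi_0$ is affine, and $\partial_3\Phi(0,z)$ has the sign of $z-z_0$ for $z\ge a$.

\begin{lemma}\label{lem:section}
For every $D>z_0$ there is a compact convex set $E\subset\{x_3>\frac12\}$, with smooth boundary and even in $x_2$, such that:
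\begin{enumerate}
\item $\theta_0$ and $(0,2D)$ lie in $\Int E$;
\item $\partial\Phi$ points strictly outward along $\partial E$;
\item for $s_\pm\in E$ and $t_\pm\ge0$, the function $\Phi+t_-|\theta-s_-|^2+t_+|\theta-s_+|^2$ has a unique minimum point on $\R^2$, and this point lies in $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a smooth convex function $w$ with $w(z_0)=0$, with $(z-z_0)w'(z)>0$ for $z\ne z_0$, and with $\{w\le1\}=[z_-,2D+1]$, where $z_-$ is slightly less than $z_0$. Let $E=\{w(x_3)+\lambda x_2^2\le1\}$. For large $\lambda$ we have $E\subset\mathcal G$. Since $\Phi$ is even in $x_2$ and $\partial_2^2\Phi\ge c>0$ on $E$,
\[
\partial\Phi\cdot\partial(w+\lambda x_2^2)\ge w'(x_3)\,\partial_3\Phi(0,x_3)+(2c\lambda-C)x_2^2.
\]
For large $\lambda$ this is positive on $\partial E$, which proves (1) and (2).

By (2) and the convexity of $E$, the gradient of the function in (3) also points outward. So this function has a critical point in $\Int E$. That point lies in $\mathcal G$, and the function differs from $\Phi_0$ by a convex function. Hence it is the unique global minimum point.
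\end{proof}

\subsection{The second body}

Let $N$ be the Minkowski functional of $E-\theta_0$. On $\R\times\R^2$ consider the convex function
\[
F_0(\ell,\theta)=N\big(\theta-\theta_0-\ell(\beta-\theta_0)\big)+\ell-1.
\]
The set $\mathcal C=\{\ell\ge0,\,F_0\le0\}$ is the solid cone with base $\{0\}\times E$ and apex $(1,\beta)$.

Define $F$ by replacing $N$ with its radial mollification at scale $\eta$ and then adding $\eta(\ell^2+|\theta|^2)$. Then $F$ is smooth, $F\ge F_0$ and $\partial^2F\ge2\eta$. Put
\[
J(\theta)=2\,\partial_\ell F(0,\theta)-\partial\psi(\theta)\cdot\partial_\theta F(0,\theta).
\]
On $\partial E$, Euler's identity for $N$ gives $\partial_\ell F_0=\partial N\cdot(\theta-\beta)$. So as $\eta\to0$, the function $J$ converges uniformly near $\partial E$ to a function that equals $\partial N\cdot\partial\Phi>0$ on $\partial E$.

Let $\ell_*=(z_0+h)/(z_0+2h)<1$, so that $\ell_*\beta+(1-\ell_*)\theta_0=(0,-h)$. We fix $\eta$ so small that
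\begin{gather}
J>0\quad\text{on }\{\theta\in E:F(0,\theta)\ge0\},\label{eq:J}\\
F<0\quad\text{at }(0,\theta_0),\ (0,(0,D)),\ (0,(0,2D))\text{ and }(\ell_*,(0,-h)).\label{eq:inside}
\end{gather}

Let $s=(1+x_1^2)^{1/2}$, so that $s''=s^{-3}$ and $\int s^{-3}dx_1=2$. Define $c(x_1,\theta)$ to be the solution, vanishing as $|x_1|\to\infty$, of
\[
\partial_1^2c=\big(\partial_\theta V-\tfrac12s^{-3}\partial\psi\big)\cdot\partial_\theta F(0,\theta).
\]
The right side is even in $x_1$, has integral zero, and is $O(s^{-3})$ together with its $\theta$-derivatives. So $c$ exists, and $c=O(s^{-1})$ and $\partial_1c=O(s^{-2})$. These bounds also hold for $\theta$-derivatives, locally uniformly in $\theta$.

Fix $L$ so that $|\theta|<L$ on $\mathcal C$. On $\mathcal W=\{\ep|x_1|<2,\ |\theta|<L\}$ define
\[
G=F(\ep s,\theta)+\ep c,\qquad B_2=\{x\in\mathcal W:G\le0\}.
\]
Write $\pi(x)=(\ep|x_1|,\theta)$. Then $G=F\circ\pi+O(\ep)$. So $\pi(B_2)$ lies within distance $o(1)$ of $\mathcal C$ as $\ep\to0$. In particular, $B_2$ is compact and disjoint from $B_1$.

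Let $o=(0,\theta_0)$. On $\{G=0\}$ the convexity of $F$ gives
\[
(x-o)\cdot\partial G\ge F(\ep s,\theta)-F(0,\theta_0)+O(\ep)=-F(0,\theta_0)+O(\ep)>0.
\]
Hence $B_2$ is admissible. By \eqref{eq:inside}, its interior contains the triangle \eqref{eq:triangle} with $R=\ell_*/\ep$.

\subsection{Convexity}

Throughout this subsection, $g=e^{-2U}k$ is any smooth metric for which \eqref{eq:est} holds. Constants may depend on $D$ and $\eta$, but not on $\ep$.

\begin{lemma}\label{lem:hess}
There is $\delta>0$ such that, for small $\ep$, we have $\nabla_g^2G>0$ at every point $x$ with $G(x)\ge0$ and $\operatorname{dist}(\pi(x),\mathcal C)<\delta$.
\end{lemma}

\begin{proof}
By \eqref{eq:est}, for a vector $v=(v_1,v')$,
\[
\nabla_g^2G(v,v)=\partial^2G(v,v)+2\ep\,dV(v)\,dG(v)-\ep|v|^2\,\partial V\cdot\partial G+O(\ep^2s^{-1-q})|v|^2.
\]
On $\mathcal W$ we have
\[
\partial_1V=O(s^{-2}),\quad\partial_\theta V=O(s^{-3}),\quad\partial_1G=O(\ep),\quad\partial_\theta G=\partial_\theta F(0,\theta)+O(\ep s).
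\]
The terms $\ep v_1^2\,\partial_\theta V\cdot\partial_\theta F(0,\theta)$ that come from $\ep\,\partial_1^2c$ and from $-\ep|v|^2\partial V\cdot\partial G$ cancel. What remains is
\begin{equation}\label{eq:hess}
\begin{split}
\nabla_g^2G(v,v)&\ge2\eta\big(\ep^2s'^2v_1^2+|v'|^2\big)+\tfrac12\ep s^{-3}J(\theta)v_1^2\\
&\quad-C\big(\ep^2s^{-1-q}v_1^2+\ep s^{-2}|v_1||v'|+\ep|v'|^2\big).
\end{split}
\end{equation}

By \eqref{eq:J} and compactness, there are $\delta,c_1>0$ such that $J\ge c_1$ at those points in the statement where $\ep|x_1|\le\delta$. Where $\ep|x_1|\ge\delta$, we have $\ep s^{-3}=O(\ep^4)$. Since $s'^2+s^{-2}=1$, in both cases the first line of \eqref{eq:hess} is at least a fixed positive multiple of
\[
\mathcal Q=(\ep^2+\ep s^{-3})v_1^2+|v'|^2.
\]
The second line is $o(1)\mathcal Q$ uniformly. For its first term, treat $s\le\ep^{-1/4}$ and $s\ge\ep^{-1/4}$ separately. The other two terms are $O(\sqrt\ep)\mathcal Q$.
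\end{proof}

\begin{lemma}\label{lem:geodesic}
Let $\gamma$ be a minimizing geodesic of $g$ with endpoints in $B_2$. Then $\pi(\gamma)$ lies within distance $o(1)$ of $\mathcal C$ as $\ep\to0$, uniformly in $g$ and $\gamma$.
\end{lemma}

\begin{proof}
We argue along a sequence $\ep\to0$ and pass to subsequences freely. Since $\gamma$ minimizes length, its length in a Euclidean ball of radius $r$ is at most $Cr$. Its Euclidean curvature is at most $C\ep\langle x\rangle^{-1-q}$. So its direction turns by at most $C\ep$ in total, and by at most $C\ep r^{-q}$ outside $\{|x|\le r\}$.

Suppose first that $\gamma$ has length $o(\ep^{-1})$. Then it lies within distance $o(1)$ of its chord, along which $\ep|x_1|$ varies by $o(1)$. The claim follows from the convexity of $\mathcal C$.

Otherwise the length is at least a fixed multiple of $\ep^{-1}$. Then $\gamma$ makes an angle $O(\ep)$ with the $x_1$-axis, so it is a uniformly Lipschitz graph $\theta(\ell)$ over an interval in $\ell=\ep x_1$. By the turning estimate, these graphs converge uniformly to a function on an interval $[\ell_-,\ell_+]$ that is affine on each side of $0$. Let $\theta_\pm$ be its end values, so that $(|\ell_\pm|,\theta_\pm)\in\mathcal C$. By the convexity of $\mathcal C$, it remains only to show that $\theta_*:=\lim\theta(0)$ lies in $E$ when $\ell_-<0<\ell_+$.

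By \eqref{eq:est}, the $g$-length of any uniformly Lipschitz graph of this kind is
\[
\int dx_1+\frac\ep2\int|\theta'(\ell)|^2\,d\ell-\ep\int V\big(x_1,\theta(\ep x_1)\big)\,dx_1+o(\ep).
\]
Compare $\gamma$ with the broken line that has the same endpoints and a vertex at $(0,\theta)$. Since $\partial_\theta V=O(s^{-3})$, the difference of the two integrals of $V$ converges to $\psi(\theta_*)-\psi(\theta)$. The Dirichlet integral is lower semicontinuous. Therefore $\theta_*$ minimizes
\[
\frac{|\theta-\theta_-|^2}{2|\ell_-|}+\frac{|\theta-\theta_+|^2}{2|\ell_+|}-\psi(\theta)\qquad\text{over }\theta\in\R^2.
\]
Write $\theta_\pm=|\ell_\pm|\beta+(1-|\ell_\pm|)s_\pm$ with $s_\pm\in E$. Up to an additive constant, the last function equals
\[
\Phi(\theta)+\sum_\pm\frac{1-|\ell_\pm|}{2|\ell_\pm|}\,|\theta-s_\pm|^2.
\]
So $\theta_*\in E$ by Lemma~\ref{lem:section}(3).
\end{proof}

\begin{proposition}\label{prop:convex}
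For small $\ep$, both $B_1$ and $B_2$ are convex in $(\R^3,g)$.
\end{proposition}

\begin{proof}
The body $B_1$ is a fixed Euclidean ball, so it is convex. By Lemma~\ref{lem:hess}, $\partial B_2$ has positive definite second fundamental form. Suppose that a minimizing geodesic with endpoints in $B_2$ leaves $B_2$. By Lemma~\ref{lem:geodesic} it stays in $\mathcal W$, and $G$ attains a positive maximum along it at a point to which Lemma~\ref{lem:hess} applies. This is impossible.
\end{proof}

\subsection{Equilibrium}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
Let $X$ be an obstruction on $B_2$, and let $T\subset\Int B_2$ be the triangle \eqref{eq:triangle} with $R=\ell_*/\ep$. Put $M=\max_T|X|$. In this proof, constants may depend on $\kappa$ and $h$, but not on $D$ or $\ep$.

If $\ep$ is small in terms of $D$, then $T$ has diameter at most $2/\ep$ and distance at least $D/2$ from the origin. By \eqref{eq:est}, the integral of $|\partial U|+|\partial k|$ along any segment in $T$ is at most $C(\ep D^{-1}+\ep^2)$. So Lemma~\ref{lem:obs}(2) gives
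\[
\big|(X(y)-X(y'))\cdot(y-y')\big|\le C(D^{-1}+\ep)M\qquad\text{for }y,y'\in T.
\]

By symmetry and \eqref{eq:est}, $\nabla U(Q_1)$ is a positive multiple of $e_3$. At the tip, \eqref{eq:est} and the expansion of $V$ give
\[
\nabla U(P)=\ep|P|^{-3}\big(P+O(\ep^q)\big).
\]
Since $X(\nabla U)\ge0$, we obtain $X_3(Q_1)\ge0$ and $X(P)\cdot P\ge-C\ep^qM$.

Thus the inequalities in Lemma~\ref{lem:truss} hold with $\vartheta=C(D^{-1}+\ep^q)$. Choose $D$ large, then $\eta$ as above, and then $\ep$ small, so that $\vartheta<c_0h$. Then $X$ vanishes on $T$, and $X\equiv0$ by Lemma~\ref{lem:obs}(3).

Theorem~\ref{thm:criterion} now gives a static two-body solution with $|\tau|\le\kappa\rho$ that satisfies \eqref{eq:est}. Its bodies are convex by Proposition~\ref{prop:convex}.
\end{proof}

\section{Separation by minimal planes}\label{sec:minimal}

In this section $\mathsf G=O(2)$, the function $\mu_1$ is radial, and $\varrho=(x_1^2+x_2^2)^{1/2}$. By the uniqueness in Lemma~\ref{lem:reduced}, the pair $(k_\ep,U_\ep)$ is spherically symmetric. So outside $B_1$ it is a Schwarzschild solution of positive mass, and $\nabla U_\ep$ is a positive multiple of $x$.

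In the vacuum region the reduced system shows that $\Delta k_\ep$ and $\Delta U_\ep$ are $O(|x|^{-2-2q})$. Since $2q>1$, it follows that
\begin{equation}\label{eq:decay}
|\partial k_\ep|+|\partial U_\ep|=O(|x|^{-2}).
\end{equation}

\subsection{Rotationally symmetric minimal planes}

Minimal planes in general asymptotically flat manifolds are constructed in \cite{CK}. The following elementary case is enough here.

\begin{lemma}\label{lem:plane}
Let $g$ be a smooth invariant metric with $|g-\gb|+\langle x\rangle|\partial g|\le\delta\langle x\rangle^{-q}$, where $\delta$ is small. For each $z\in\R$ there is a unique entire minimal graph $x_3=f(\varrho)$ with $f(0)=z$, and it satisfies $|f'|\le C\delta$. If such metrics converge in $C^1_{\rm loc}$ to another such metric, then the graphs converge locally uniformly.
\end{lemma}

\begin{proof}
The area of a graph has the form $2\pi\int\varrho\,\mathcal L(\varrho,f,f')\,d\varrho$. For $|f'|\le1$, the function $\mathcal L$ is $O(\delta)$-close to $(1+f'^2)^{1/2}$, together with its derivatives in $f'$, and $|\mathcal L_f|\le C\delta(1+\varrho)^{-1-q}$. The minimal surface equation is
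\[
\mathcal L_{f'}=\frac1\varrho\int_0^\varrho\varrho\,\mathcal L_f\,d\varrho.
\]
The left side can be inverted for $f'$. The contraction principle then gives a unique $C^1$ solution near $\varrho=0$, with $f'(0)=0$ by symmetry. The resulting surface is smooth by elliptic regularity.

The right side is $O(\delta)$, so $|f'|\le C\delta$ and the solution exists for all $\varrho$. The last assertion follows from the equation, the Arzel\`a--Ascoli Theorem and uniqueness.
\end{proof}

\begin{lemma}\label{lem:log}
Let $g=e^{-2U_\ep}k_\ep$. If $z$ is large, then the graph of Lemma~\ref{lem:plane} lies above $B_1$, and $f(\varrho)\to-\infty$ as $\varrho\to\infty$.
\end{lemma}

\begin{proof}
The first assertion follows from the slope bound. For the second we may pass to isotropic coordinates, since the ratio of the two radial coordinates tends to $1$. After rescaling, we have $f(0)=1$ and $g=(1+\frac m{2|x|})^4\gb$, where $m>0$ is as small as we like. With $w=\varrho f'(1+f'^2)^{-1/2}$, the minimal surface equation is
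\[
w'=-\frac{2m\varrho\,(f-\varrho f')}{(1+\frac m{2|x|})\,|x|^3\,(1+f'^2)^{1/2}},\qquad w(0)=0.
\]
As long as $|f'|\le\frac12$, we have $|x|\ge c(1+\varrho)$ and $|w'|\le Cm\varrho(1+\varrho)^{-2}$. Hence $|f'|\le Cm(1+\varrho)^{-1}\log(2+\varrho)$ for all $\varrho$, and
\[
|f-1|+\varrho|f'|\le Cm\log^2(2+\varrho).
\]
Substituting this into the equation gives
\[
\lim_{\varrho\to\infty}w=-2m\int_0^\infty\varrho\,(1+\varrho^2)^{-3/2}\,d\varrho+O(m^2)=-2m+O(m^2)<0.
\]
So $f$ tends to $-\infty$ logarithmically.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:minimal}]
Fix a small $\ep$ and a graph $f$ as in Lemma~\ref{lem:log}. Given $h>0$, choose $R$ much larger than $h$ with $f(R)<-h$. Let $T$ be the triangle \eqref{eq:triangle} with $D=R$. Its lower edge has slope less than $-1$, so $T$ lies above the graph.

The solid obtained by rotating $T$ about the $x_3$-axis is star-shaped about $(0,0,\frac32R)$, with a continuous positive radial function. Approximating that function from above gives an admissible domain $B_2$ that lies above the graph and contains $T$ in its interior.

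Let $X$ be an obstruction on $B_2$. Since $\nabla U_\ep$ is a positive multiple of $x$, we have $X_3(Q_1)\ge0$ and $X(P)\cdot P\ge0$. The triangle has diameter at most $4R$ and distance at least $R/4$ from the origin. By \eqref{eq:decay} and Lemma~\ref{lem:obs}(2), the first inequality in Lemma~\ref{lem:truss} holds with a constant $\vartheta$ independent of $h$ and $R$. Taking $h>\vartheta/c_0$, we conclude from Lemmas~\ref{lem:truss} and~\ref{lem:obs}(3) that $X\equiv0$.

Theorem~\ref{thm:criterion} gives axially symmetric static two-body solutions arbitrarily close to $(k_\ep,U_\ep)$. By Lemma~\ref{lem:plane}, those that are close enough contain an entire minimal graph that lies above $B_1$ and below $B_2$.
\end{proof}

\subsection{The dominant energy condition}

\begin{proof}[Proof of Theorem~\ref{thm:dec}]
Take $\kappa=1$. Let $B_2$ be the ball with center $(0,0,20)$ and radius $19.4$. It lies in $\{x_3\ge0.6\}$, and its interior contains the disc $\mathcal D=\{x_3=1,\ \varrho\le3\}$.

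Let $dA$ be the area measure of $\mathcal D$. Let $ds$ and $\mathbf t$ be the length measure and the unit tangent of $\partial\mathcal D$. A membrane stretched on a hoop is described by
\[
\sigma=-(e_1\otimes e_1+e_2\otimes e_2)\,dA+3\,\mathbf t\otimes\mathbf t\,ds,\qquad2\mu=-dA+6\,ds.
\]
In the Euclidean metric, $\sigma$ is divergence free and $|\sigma|=dA+3\,ds=2\mu-\tr\sigma$. Since $V=-|x|^{-1}$ outside $B_1$,
\[
\int2\mu\,\partial_3V=-2\pi\big(1-10^{-1/2}\big)+36\pi\cdot10^{-3/2}<0.
\]
Mollify $(\mu,\sigma)$, and add to $\mu$ a small nonnegative bump function that is positive on the support of the mollified pair. We obtain a fixed pair $(\mu,\sigma)\in C_c^\infty(\Int B_2)$ with $\partial_j\sigma^{ij}=0$ and $\int\mu\,\partial_3V<0$. It is $\mathcal K$-valued for all small $\ep$.

Let $X$ be an obstruction on $B_2$. Fix a closed ball $B'\subset\Int B_2$, concentric with $B_2$, that contains the support of this pair, and put $M=\max_{B'}|X|$. By Lemma~\ref{lem:obs}(1), $|e(X)|\le C\ep M$ on $B'$. Korn's inequality and invariance give a constant $c$ with
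\[
|X-c\,dx_3|\le C\ep M\qquad\text{on }B'.
\]
The inequality $X(\nabla U)\ge0$ at the center of $B'$ gives $c\ge-C\ep M$. On the other hand, \eqref{eq:obs} and \eqref{eq:est} give
\[
0\le\langle X,\Lambda(\mu,\sigma)\rangle=2\ep c\int\mu\,\partial_3V+O(\ep^2M),
\]
so $c\le C\ep M$. Hence $M\le C\ep M$. For small $\ep$ this forces $M=0$, and so $X\equiv0$.

Theorem~\ref{thm:criterion} gives static two-body solutions with $|\tau|\le\rho$ that satisfy \eqref{eq:est}. For small $\ep$ both Euclidean balls are convex. By Lemma~\ref{lem:plane}, the minimal graph through $(0,0,0.35)$ has slope $O(\ep)$, so it separates them.
\end{proof}

\end{document}
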